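\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\ch}{\mathrm{ch}}

\title{{\bf Vertex operator algebras and the modular data of Lie type
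$\mathrm{GL}_r$ and $\mathrm{U}_r$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ep>1$ be a real quadratic unit of norm one, other than
$(3+\sqrt5)/2$. Let $(S,T)$ be one of the pairs of matrices of type
$\mathrm{GL}_r$ or $\mathrm{U}_r$ that Schopieray obtains by evaluating
Deligne-Lusztig theory at $\ep$. We prove that for every $r$, every lattice
and every aligned level $k$, this pair is the modular data of a pseudo-unitary
modular tensor category. In particular, its Verlinde coefficients are
nonnegative integers. The categories are obtained by Galois conjugation from
modules for an extension of a tensor product of principal $W$-algebras at
irrational levels. We classify the irreducible modules of this extension and
compute the action of $\tau\mapsto-1/\tau$ on their characters.
\end{abstract}

\setcounter{section}{-1}
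\section{Introduction}

In 2014, Evans and Gannon \cite{EG} observed that the modular data of the
doubles of near-group categories appear to be assembled from two finite
abelian groups with quadratic forms. Grossman and Izumi \cite{GI} found
further families of this kind. Schopieray \cite{S} has recently recognized the
two groups as the maximal tori of a group of Lie type of rank one, with the
order of the finite field replaced by a real quadratic unit $\ep$. His
construction gives matrices $S$ and $T$ of types $\mathrm{GL}_r$ and
$\mathrm{U}_r$ for every $r$. They satisfy the relations of the modular group
when the quadratic forms are ``aligned.'' The main theorem of \cite{S}
produces modular data in relative rank one. Higher rank and the existence of
categories are left to the conjectures in Section 8 of that paper. There are
two problems: to show that the Verlinde coefficients are nonnegative integers,
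and to find modular tensor categories with these modular data.

Much is known in rank one. Infinite families of near-group and Haagerup-Izumi
categories were constructed by Radchenko-Wheeler \cite{RW}, T.-C. Huang
\cite{TH} and Gannon-Schopieray-Yadav \cite{GSY}, and their centers are
described in \cite{GRW} and \cite{GSY}. These works solve polynomial equations
that are special to quadratic categories. Gang and Kim \cite{GK} proposed
nonunitary Haagerup-Izumi modular data on physical grounds, and Evans
\cite{Ev} proved, with the help of a computer, that corresponding vertex
operator algebras are rational in several cases. Extensions of the Virasoro
algebra of the type we need go back to Flohr \cite{Fl}.

By the work of Moore-Seiberg \cite{MS} and Y.-Z. Huang \cite{H1}, the matrix
of $\tau\mapsto-1/\tau$ on the characters of a suitable rational vertex
operator algebra is the $S$-matrix of a modular tensor category. McRae
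\cite{Mc} extended their method to algebras not known beforehand to be
rational. Both problems can therefore be solved by finding an algebra with the
right characters. Our candidate is obtained by gluing $W$-algebras of
$\mathfrak{gl}_r$ around a cycle. Such gluings were introduced by
Creutzig-Gaiotto \cite{CG} and Feigin-Gukov \cite{FG}, and are justified by
\cite{CKM}, \cite{Mo} and \cite{CDN}. The difficulty is that the glued algebra
is an infinite extension of an algebra which is not rational, so that the usual
extension theory says little about its modules.

In this paper, we solve both problems for every $r$, every lattice and every
aligned level $k$, provided that $\ep\ne(3+\sqrt5)/2$ (Theorem \ref{main}). We
do not construct the irreducible modules directly. Locality imposes one family
of equations on their characters, and $\tau\mapsto-1/\tau$ turns it into a
family of difference equations. The common solutions are combinations of the
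theta functions of the tori. A monodromy argument and an integrality argument
then show that the coefficients are irreducible characters of products of
symmetric groups. Our proof does not cover the one excluded unit, or aligned
families of quadratic forms other than the levels $k$. We prove
pseudo-unitarity but not unitarity.

Section 1 contains the definition of $S$ and $T$ and three results on the
lattices attached to them. In Section 2, we construct a vertex operator algebra
$V$. We prove that it is $C_2$-cofinite in Section 3 and rational in Section 4.
In Section 5, we classify its irreducible modules and prove the main theorem.

\section{Tori, levels, lattices and Fourier transforms}

We write $\e(z)=e^{2\pi iz}$. Fix $r\ge2$ and $F\in SL(2,\Z)$ with
$|\mathrm{tr}\,F|\ge4$. Let $\eta\ep$ be an eigenvalue of $F$, with $\eta=\pm1$
and $\ep>1$. Thus $F$ is multiplication by $\eta\ep$ on a lattice in $\Q(\ep)$,
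and the only unit excluded is $(3+\sqrt5)/2$. The type is $\mathrm{GL}_r$ if
$\eta=1$ and $\mathrm{U}_r$ if $\eta=-1$. We recall the construction of
\cite[Section 3]{S} in these cases.

For $w\in S_r$, the {\it torus} $T_w$ is the group
$\{x\in(\R^2/\Z^2)^r\mid Fx=wx\}$. It is the product of the groups
$\mathrm{Fix}(F^d)$, where $d$ runs over the cycle lengths of $w$, and so
\begin{equation}\label{order}
|T_w|^{1/2}=\prod_d(\ep^{d/2}-\eta^d\ep^{-d/2}).
\end{equation}
Let $\omega$ be the standard symplectic form on $\R^2$ and on $(\R^2)^r$. Let
$\vartheta:\Z^2\to\Z/2\Z$ be $F$-invariant and satisfy
$\vartheta(n+n')=\vartheta(n)+\vartheta(n')+\omega(n,n')$. One can always take
$\vartheta_0(n)=n_1^2+n_1n_2+n_2^2$, which is $SL(2,\Z)$-invariant. Lift
$x\in T_w$ to $(\R^2)^r$, put $\hat x=w^{-1}Fx-x\in(\Z^2)^r$ and
\begin{equation}\label{level}
q_w(x)=\e\Big(\tfrac12\omega(x,\hat x)+\tfrac12\sum_j\vartheta(\hat x_j)\Big),
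\qquad \langle x,x'\rangle_w=\e(\omega(x,\hat x')).
\end{equation}
This is formula (8) of \cite{S}, with the sign written so as to apply to the
odd lattice $\Z^r$. For $k$ prime to all $|T_w|$, the {\it level $k$} is the
family of quadratic forms $q_w^k$. Put $\sg(w)=\mathrm{sgn}(w)$ if $\eta=1$ and
$\sg(w)=\mathrm{sgn}(ww_0)$ if $\eta=-1$, where $w_0$ is the longest element.
The level is {\it aligned} if $\sg(w)|T_w|^{-1/2}\sum_xq_w(x)^k$ is independent
of $w$.

Let $\LL^T$ be the space of $S_r$-invariant functions on the set of pairs
$(w,x)$ with $x\in T_w$, with the inner product
$\frac1{r!}\sum c\,\overline{c'}$. The coordinates of $x$ form a union of
$F$-orbits $o$ with multiplicities $n_o$. Put $G_x=\prod_oS_{n_o}$. The
permutation $w^{|o|}$ acts on the $n_o$ indices at which $x$ equals a given
point of $o$, so $w$ determines a conjugacy class in $G_x$. This identifies the
functions supported on the orbit $S_rx$ isometrically with the class functions
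on $G_x$. A {\it label} $A$ is an orbit $S_rx$ together with an irreducible
character of $G_x$. Let $\chi_A\in\LL^T$ be this character, multiplied by a
sign. The unit label $1$ has $\chi_1(w,x)=\delta_{x,0}$. Then
\begin{equation}\label{S}
S_{AA'}=\frac1{r!}\sum_{w\in S_r}\frac{\sg(w)}{|T_w|^{1/2}}
\sum_{x,x'\in T_w}\chi_A(w,x)\chi_{A'}(w,x')\langle x,x'\rangle_w^{-k},
\end{equation}
and $T$ is diagonal, with $T_{AA}=q_w(x)^k$ for $(w,x)$ in the support of
$\chi_A$. The signs of the $\chi_A$ are the Deligne-Lusztig signs. They are
characterized by $S_{1A}>0$.

We now realize the tori as discriminant groups. The matrix $\eta F$ is conjugate
to a word of length at least three in
$R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ which contains
both letters. Reversing the orientation of $\Z^2$ exchanges the letters and
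replaces $k$ by $-k$. So we may assume that $R$ occurs $m\ge2$ times. The matrix
$g(a)=\left(\begin{smallmatrix}0&1\\-1&a\end{smallmatrix}\right)$ becomes
$L^{a-2}R$ in the basis $(1,1),(0,1)$. Thus we may assume that
$$F=\eta\, g(a_m)\cdots g(a_1),\qquad m\ge2,\quad a_i\ge2.$$
Extend the $a_i$ periodically. The Perron eigenvector gives a positive sequence
with $u_{i+1}=a_iu_i-u_{i-1}$ and $u_{i+m}=\ep u_i$. The numbers
$\kappa_i=u_{i+1}/u_i$ are irrational, and
\begin{equation}\label{kappa}
\kappa_i+\kappa_{i-1}^{-1}=a_i,\qquad \kappa_1\cdots\kappa_m=\ep.
\end{equation}
Put $b_i=\sqrt{\kappa_i}$ and $\zeta_i=\e(\kappa_i)$.

Let $\h$ be the Euclidean space $(\R^r)^m\oplus\R^2$, with elements
$P=(P_1,\dots,P_m;p)$. The group $\bW=S_r^m$ permutes the standard basis
$e_{ij}$ of $(\R^r)^m$. Put $e_{0j}=\eta e_{mj}$ and, for $1\le i\le m$,
$$\ell_{ij}=b_ie_{ij}+(0;a_i,0),\qquad \ell'_{ij}=b_{i-1}^{-1}e_{i-1,j}.$$
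Let $D=\{p\in\Z^2\mid p_1+p_2\in2\Z\}$. For $\bw=(w_1,\dots,w_m)\in S_r^m$, let
$\Lambda_\bw\subset\h$ be generated by $D$ and the vectors
$\ell_{ij}-\ell'_{i,w_i(j)}$. The group $\bW$ permutes the tuples $\bw$ and
these lattices. It carries each tuple to one of the form $(w,1,\dots,1)$, for
which we write $\Lambda_w$. The subgroup preserving this form is the diagonal
$S_r$, which acts on $w$ by conjugation.

\begin{lemma}\label{disc}
$\Lambda_w$ is an even lattice of full rank. With the form $\e(\frac12(P,P))$,
its discriminant group is an orthogonal sum $T_w\oplus Y$. Here $T_w$ carries
the form $q_w$ for $\vartheta=\vartheta_0$, and $Y$ has order $4$ and does not
depend on $w$.
\end{lemma}
\pf
Extend $\xi\in(\R^r)^m$ by $\xi_{i+m}=\eta w\xi_i$, and put
$$P(\xi)_i=b_i\xi_i-b_i^{-1}\xi_{i+1},\qquad
\nu_i=a_i\xi_i-\xi_{i-1}-\xi_{i+1}.$$
By (\ref{kappa}), the map $\xi\mapsto P(\xi)$ is injective and
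$(P(\xi'),P(\xi))=\sum_{i=1}^m(\xi'_i,\nu_i)$. So $K=P(\Z^{rm})\oplus\Z^2$ is an
integral lattice, and $\Lambda_w$ is its even sublattice. Let $s$ be the vector
with all $\xi_{ij}$ $(1\le i\le m)$, $p_1$ and $p_2$ equal to $\frac12$, and let
$s'=(0;1,0)$. Both are $\bW$-invariant and independent of $w$, and $2s$ is
characteristic for $K$. They generate a nondegenerate subgroup $Y$ of order
$4$. Its orthogonal complement is $K^*/K$, with the form
\begin{equation}\label{form}
\e\big(\tfrac12(P,P)+(P,s)\big)
=\prod_{i=1}^m\e\big(\tfrac12(\xi_i,\nu_i)+\tfrac12(\nu_i,\nu_i)\big).
\end{equation}
We have $P(\xi)\in K^*$ exactly when all $\nu_i$ are integral. Put
$x^{(i)}=(\xi_{i-1},\xi_i)$. Since $g(a_i)x^{(i)}=x^{(i+1)}+(0,\nu_i)$, the map
$\xi\mapsto x^{(1)}$ identifies $K^*/K$ with $T_w$.

To compare the forms, consider the group $(\R^2)^r\times\C^\times$ with the
product $(x,t)(x',t')=(x+x',tt'\e(\frac12\omega(x,x')))$. The elements
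$(n,(-1)^{\sum\vartheta_0(n_j)})$ with $n$ integral form a subgroup invariant
under $SL(2,\Z)\times S_r$. By (\ref{level}), $w^{-1}F$ multiplies the left
coset of $(x,1)$ by $q_w(x)^{-1}$. On the other hand, $g(a_i)$ sends the coset
of $(x^{(i)},1)$ to that of $(x^{(i+1)},1)$ divided by the $i$-th factor in
(\ref{form}). So the two forms agree.
\epf

Since $\kappa_i\notin\Q$, each coordinate $P_{ij}$ of a vector
$P\in\Lambda_\bw^*$ is uniquely of the form $b_i\xi-b_i^{-1}\xi'$ with
$\xi,\xi'\in\Q$. Hence the pair $(S_rx,y)$ given by Lemma \ref{disc} depends only
on $P$. We call it the {\it class} of $P$. It is determined by the unordered
numbers $P_{mj}$ modulo $b_m\Z+b_m^{-1}\Z$, together with $(P,s)$ and $(P,s')$
modulo $\Z$.

Put $\LL=\LL^T\otimes\C^Y$. An element $c\in\LL$ is the same as a $\bW$-invariant
function $c(\bw,P)$ of $\bw$ and $P\in\Lambda_\bw^*/\Lambda_\bw$. We attach to
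it the measure
$$\m_c=\frac1{|\bW|}\sum_\bw\sum_{P\in\Lambda^*_\bw}c(\bw,P)\delta_P.$$
Let $\mathcal F$ be the Fourier transform with kernel $\e(-(P,P'))$. Poisson
summation gives $\mathcal F\m_c=\m_{\mathsf Sc}$, where $\mathsf S$ is the unitary
operator on $\LL$ given by the finite Fourier transforms of the groups
$T_w\oplus Y$. For a measure $\m$, we write $\m[P]$ for the total mass of the
orbit $\bW P$.

\begin{prop}\label{integral}
The map $c\mapsto\m_c$ is injective, and
$\m_c[0]=(c,\chi_1\otimes\delta_0)$. If all $\m_c[P]$ are integers, then $c$ is
an integral combination of the functions $\chi_A\otimes\delta_y$.
\end{prop}
\pf
Fix $(w,x,y)$ and a partition of $\{1,\dots,r\}$ whose parts are permuted by
$w$, such that $x$ is constant on each part. Let $B\subset S_r$ be the group
preserving each part. Choose $P\in\Lambda_w^*$ representing $(x,y)$ such that,
for each $i$, we have $\xi_{ij}=\xi_{il}$ exactly when $j$ and $l$ lie in the
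same part. The stabilizer of $P$ is $B^m$. If $P\in\Lambda^*_\bw$, then $\bw$
must match equal rational coordinates. So the tuples $\bw$ with
$P\in\Lambda^*_\bw$ are exactly those in $Bw\times B^{m-1}$, and
\begin{equation}\label{average}
\m_c[P]=\frac1{|B|}\sum_{w'\in Bw}c(w',x,y).
\end{equation}
The cases $B=1$ and $B=S_r$ give the first two assertions. The averages
(\ref{average}) include those of $c(\cdot,x,y)$ over all Young subgroups of
$G_x$. The corresponding permutation characters span the group of virtual
characters, which gives the last assertion.
\epf

We call a measure $\m$ on $\h$ {\it moderate} if $e^{-a(P,P)}\m$ is a finite
measure for every $a>0$.

\begin{prop}\label{poisson}
Let $\m$ and $\m'$ be moderate $\bW$-invariant measures supported on
$\bigcup_\bw\Lambda^*_\bw$. Suppose that $\int\mathcal Ff\,d\m=\int f\,d\m'$
whenever $f$ is a $\bW$-invariant polynomial times $e^{-\pi(P,P)}$. Then
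$\m=\m_c$ for some $c\in\LL$.
\end{prop}
\pf
By averaging, the identity holds for all polynomials. It then holds for
$f=e^{(v,P)-\pi(P,P)}$ with $v\in\h_\C$, since both sides are entire in $v$ and
have the same Taylor series. These functions separate moderate measures, and
their span is stable under $\mathcal F$.

Let $E_v$ be multiplication by $\e((P,v))$, and let $R_v$ be translation by $v$.
By the support condition, $\m$ and $\m'$ are killed by $E_p-1$ for $p\in D$, and
by $\sum_j(E_{n\ell_{ij}}-E_{n\ell'_{ij}})$ for all $i$ and all $n\in\Z$. Hence
$\m$ is also killed by these operators with $R$ in place of $E$.

Let $\A$ be the tensor product of the quantum tori with invertible generators
$X_{ij},Z_{ij}$ and relations $X_{ij}Z_{ij}=\zeta_iZ_{ij}X_{ij}$. Modulo $\Z$, we
have $(\ell_{ij},\ell_{ij})\equiv\kappa_i\equiv-(\ell'_{ij},\ell'_{ij})$, and all
other inner products of these vectors vanish. So the moderate measures form an
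$\A$-bimodule, with $X_{ij},Z_{ij}$ acting on the left by
$E_{\ell_{ij}},R_{\ell_{ij}}$ and on the right by $E_{\ell'_{ij}},R_{\ell'_{ij}}$.
The elements $a$ with $a\m=\m a$ form a subalgebra containing
$\sum_jX_{ij}^n$ and $\sum_jZ_{ij}^n$. Since $\zeta_i$ is not a root of unity,
taking commutators shows that it contains all $\sum_jX_{ij}^nZ_{ij}^{n'}$. These
sums generate the ring of invariants of the group $G=S_r^m$ permuting the indices
$j$.

The ring $\A$ is simple. The action of $G$ is outer, because the units of $\A$
are multiples of monomials. So $\A\rtimes G$ is simple
\cite[Theorem 2.3]{Mon}, and $\sum_gg$ generates it as an ideal. This gives
$x_l,y_l\in\A$ with $\sum_lx_lg(y_l)=\delta_{g,1}$. With
$\mathrm{tr}=\sum_gg$, we have
$a=\sum_lx_l\mathrm{tr}(y_la)=\sum_l\mathrm{tr}(ax_l)y_l$ for $a\in\A$. Put
$\m_g=\sum_lx_l\m g(y_l)$. Then $\sum_g\m_g=\m$ and
$$a\m_g=\sum_{l,l'}x_{l'}\m\,\mathrm{tr}(y_{l'}ax_l)g(y_l)=\m_gg(a).$$
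For $p\in D$, the operators $E_p$ and $R_p$ commute with both actions of $\A$.
So $\m_g$ is fixed by $E_v$ and $R_v$ for all $v\in\Lambda_g$. That is, it is
supported on $\Lambda_g^*$ and is $\Lambda_g$-periodic. Averaging
$\m=\sum_g\m_g$ over $\bW$ completes the proof.
\epf

\begin{prop}\label{schur}
An operator on $\LL$ which commutes with $\mathsf S$ and with multiplication by
all functions of the class $(S_rx,y)$ is multiplication by a class function of
$w$.
\end{prop}
\pf
The functions of $y$ and their conjugates by $\mathsf S$ generate
$\mathrm{End}\,\C^Y$, so we may ignore $Y$. Let $H_d$ be the space of
$F$-invariant functions on $\mathrm{Fix}(F^d)$. The part of $\LL^T$ on which $w$
has $m_d$ cycles of length $d$ is $\bigotimes_d\mathrm{Sym}^{m_d}H_d$. These are
inequivalent irreducible modules for $\bigoplus_{d\le r}\mathfrak{gl}(H_d)$.
For a function $f$ on $\R^2/\Z^2$, multiplication by $\sum_jf(x_j)$ comes from an
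element of this Lie algebra, and so does its conjugate by $\mathsf S$. It is
enough to show that the subalgebra $\mathfrak g$ generated by these elements is
the whole Lie algebra.

The image of $\mathfrak g$ in $\mathfrak{gl}(H_d)$ contains all diagonal matrices.
It also contains the Fourier conjugate of the projection onto $\delta_0$, which
has no zero entry. So the image is $\mathfrak{gl}(H_d)$. Since
$\ep\ge2+\sqrt3$, we have
$$\sum_{d'\le d/2}|\mathrm{Fix}(F^{d'})|<3\ep^{d/2}<|\mathrm{Fix}(F^d)|
\qquad(d\ge2),$$
and $F$ has an orbit of every length $d$. Its indicator function acts as zero on
$H_{d'}$ for $d'<d$, and as a nonzero multiple of a projection of rank one on
$H_d$. Such a projection generates $\mathfrak{gl}(H_d)$ as a Lie ideal. Descending
induction on $d$ gives $\mathfrak{gl}(H_d)\subset\mathfrak g$.
\epf

\section{$W$-algebras and the vertex operator algebra $V$}

By a module we mean a grading-restricted generalized module. We write
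$Y(v,z)=\sum v_nz^{-n-1}$, and $o(v)$ for the mode of $v$ which preserves
weights. For subspaces $M$ and $M'$ of a vertex algebra, $M\cdot M'$ is the span
of the elements $v_nv'$ with $v\in M$ and $v'\in M'$.

Let $b>0$ with $b^2\notin\Q$. Let $\W$ be the principal $W$-algebra of
$\mathfrak{gl}_r$ at shifted level $b^2$, embedded in the Heisenberg algebra of
rank $r$ by the Miura map. It is the tensor product of the $W$-algebra of
$\mathfrak{sl}_r$ and a Heisenberg algebra of rank one. Let $\rho$ be the Weyl
vector. For $P\in\C^r$, let $\pi_P$ be the Fock module of momentum
$P-(b-b^{-1})\rho$. On its lowest vector, $L(0)-c/24$ equals $(P,P)/2-r/24$. We
use the following known facts.

\begin{enumerate}
\item[(W1)] (See \cite{Ar}.) $\W$ is freely generated by fields of weights
$1,\dots,r$. As polynomials in the Heisenberg modes $J_j(-n)$, their terms of top
degree are the elementary symmetric functions of the $t_j=J_j(-1)$. Thus
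$\W/C_2(\W)=\C[t]^{S_r}$, with zero Poisson bracket. The action on the lowest
vectors of the $\pi_P$ identifies Zhu's algebra with $\C[P]^{S_r}$. We denote the
corresponding irreducible modules by $L_P$.

\item[(W2)] (\cite{Ar}, with the Kac-Kazhdan theorem.) If $L_{P'}$ is a
composition factor of the Verma module with parameter $P$, then $P'$ is
{\it linked} to $P$. Linkage is the equivalence relation generated by $S_r$ and
the moves $P\mapsto P-bn(e_j-e_l)$, where $n\in\Z$ and
$P_j-P_l\in bn+b^{-1}\Z$.

\item[(W3)] (\cite{AF}.) For dominant weights $\lambda,\mu\in\Z^r$ and
$P=b(\lambda+\rho)-b^{-1}(\mu+\rho)$, the module $L_{\lambda,\mu}=L_P$ is a
submodule of $\pi_P$. In the Grothendieck group,
$$[L_{\lambda,\mu}]=\sum_{u\in S_r}\mathrm{sgn}(u)
[\pi_{b(\lambda+\rho)-b^{-1}u(\mu+\rho)}].$$

\item[(W4)] (\cite{CDN}, with \cite{KL}.) The $L_{\lambda,\mu}$ are
$C_1$-cofinite. Their finite direct sums form a rigid vertex tensor category, in
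which $L_{\lambda,0}\boxtimes L_{0,\mu}=L_{\lambda,\mu}$. The $L_{\lambda,0}$ and
the $L_{0,\mu}$ generate braided subcategories equivalent to
$\mathcal R(e^{\pi ib^2})$ and $\mathcal R(e^{\pi i/b^2})$. Here $\mathcal R(q)$
is the category of finite-dimensional $U_q(\mathfrak{gl}_r)$-modules with weights
in $\Z^r$.
\end{enumerate}

For generic $P$, the Verma module is irreducible and equal to $\pi_P$. Traces are
polynomial in $P$, so these two modules always have the same composition factors.
The multisets $\{\e(bP_j)\}$ and $\{\e(P_j/b)\}$ are constant on a linkage class.
Since $b^2\notin\Q$, a linkage class contains at most $r!$ orbits. Put
$\square=(1,0,\dots,0)$ and $\lambda^*=-w_0\lambda$.

\begin{lemma}\label{fund}
Let $(X,\alpha,j)$ be one of $(L_{\square,0},b,1)$, $(L_{0,\square},-b^{-1},1)$
and $(L_{0,\square^*},b^{-1},r)$.
\begin{enumerate}
\item $X/C_2(X)=\C[t]^{S_r}[t_j]$, and $u_0$ acts on it as multiplication by
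$\alpha\,\partial u/\partial t_j$ for $u\in\W$.
\item If there is a nonzero intertwining operator of type
$\binom{L_{P'}}{X\,L_P}$, then $P'\in S_r(P+\alpha e_l)$ for some $l$.
\end{enumerate}
\end{lemma}
\pf
By (W3), $X$ is generated by the Fock vector $v$ of momentum $\alpha e_j$. Up to
a shift, its graded dimension is $1+q+\dots+q^{r-1}$ times that of $\W$. Apply
the ordered monomials in the modes $u_{-n}$ $(n\ge1)$ of the generators to the
vectors $L(-1)^lv$ with $l<r$. The terms of top degree are nonzero multiples of
$t_j^l$ times monomials in the derivatives of the elementary symmetric functions.
They are linearly independent, because those derivatives are algebraically
independent and $S_r$-invariant, while $t_j$ has $r$ conjugates. So we obtain a
basis of $X$. Hence $X/C_2(X)$ is generated by the $L(-1)^lv$ with $l<r$. It
embeds in the corresponding quotient $\C[t]$ of the Fock module, where the
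formula for $u_0$ is immediate.

The same $r$ vectors generate the Frenkel-Zhu bimodule $A(X)$ \cite{FZ} as a
right module. The lowest matrix elements of the vertex operators from $\pi_P$ to
$\pi_{P+\alpha e_j}$ give a bimodule map $A(X)\to\C[P]$. Here $f$ acts on the
target by $f(P+\alpha e_j)$ on the left and by $f(P)$ on the right. This map
sends $L(-1)^lv$ to a polynomial of degree $l$ in $P_j$, so it is injective. Thus
$A(X)$ is supported on the image of $P\mapsto(P+\alpha e_j,P)$ in
$(\C^r/S_r)^2$, which is closed. A nonzero intertwining operator between
irreducible modules has a nonzero lowest matrix element. This proves Part 2.
\epf

Let $\W_i$ be the algebra $\W$ with $b=b_i$. Put $p_0=(0,0)$ if $r$ is odd and
$p_0=(\frac12,\frac12)$ if $r$ is even. Let $H$ be the Heisenberg algebra of rank
two with background charge $p_0$. Thus its Fock module $\pi_p$ has momentum
$p-p_0$ and lowest weight $\frac12(p,p)-\frac12(p_0,p_0)$. Put
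$$U=\W_1\otimes\cdots\otimes\W_m\otimes H.$$
We use the notations $\pi_P$ and $L_P$, with $P\in\h_\C$, also for $U$.

Let $\deg\lambda$ be the sum of the entries of a weight $\lambda$. An
{\it index} is a tuple $\lambda=(\lambda_1,\dots,\lambda_m;p)$ of dominant weights
and $p\in\Z^2$, such that $p_1+p_2\equiv\sum_ia_i\deg\lambda_i$ modulo $2$. Put
$\lambda_{m+1}=\lambda_1$ if $\eta=1$ and $\lambda_{m+1}=\lambda_1^*$ if
$\eta=-1$. Define
$$V=\bigoplus_\lambda V_\lambda,\qquad
V_\lambda=L_{\lambda_1,\lambda_2}\otimes\cdots\otimes
L_{\lambda_m,\lambda_{m+1}}\otimes\pi_{p+p_0}.$$
Let $M_i$ be the summand with $\lambda_i=\square$, $p=(a_i,0)$ and all other
weights zero.

\begin{prop}\label{exist}
$V$ is a simple, $\N$-graded, self-contragredient vertex operator algebra
extending $U$. The product $M_i\cdot V_\lambda$ is the sum of the $V_\nu$ over
all indices $\nu$ obtained by adding $1$ to one entry of $\lambda_i$ and
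$(a_i,0)$ to $p$.
\end{prop}
\pf
The category $\mathcal R(q^{-1})$ is the reverse of $\mathcal R(q)$. The category
$\mathcal R(-q)$ is $\mathcal R(q)$ with its braiding multiplied by
$(-1)^{\deg\lambda\deg\mu}$, as one sees by changing the sign of the Hecke
generators (see \cite{KW} and \cite{Mo}). Also, $\lambda\mapsto\lambda^*$ is
induced by a braided autoequivalence. By (\ref{kappa}) and (W4), we can therefore
form the canonical algebra \cite{CKM}
$$\mathcal O_i=\bigoplus_\lambda L_{0,\lambda}\otimes L_{\lambda,0}$$
over $\W_{i-1}\otimes\W_i$. Here $\W_0=\W_m$, and $L_{0,\lambda}$ is replaced by
$L_{0,\lambda^*}$ if $i=1$ and $\eta=-1$. This algebra is supercommutative for
the parity $a_i\deg\lambda$. Its multiplication has a nonzero component from
$\lambda$ and $\mu$ to $\nu$ exactly when $\nu$ occurs in $\lambda\otimes\mu$.

The monodromy of $L_{\lambda,0}$ with $L_{0,\mu}$ is $\e(-(\lambda,\mu))=1$, so
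the $\mathcal O_i$ centralize each other. The even part of the graded tensor
product of the $\mathcal O_i$ and the lattice superalgebra of $\Z^2$ is thus a
commutative algebra. Its underlying $U$-module is $V$. The lowest weight of
$V_\lambda$ is
\begin{equation}\label{weight}
h_\lambda=\frac12\sum_i\|b_i\lambda_i-b_i^{-1}\lambda_{i+1}\|^2
+\sum_i(a_i-2)(\lambda_i,\rho)+\frac12(p,p+2p_0).
\end{equation}
The three terms are nonnegative, and $h_\lambda$ grows quadratically in
$\lambda$. Moreover $2h_\lambda$ is an integer congruent to
$r(\sum_ia_i\deg\lambda_i+p_1+p_2)$ modulo $2$. So $h_\lambda\in\N$, and $V$ is a
vertex operator algebra by \cite{CKM} and \cite{CMY}.

The $V_\lambda$ are inequivalent irreducible $U$-modules, and the product of each
with its dual contains $U$. So $V$ is simple. Since $-2p_0\in D$, the
contragredient $V'$ contains a copy of $U$, and hence a nonzero vector killed by
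$L(-1)$. This gives a nonzero module map $V\to V'$, which must be an isomorphism.
\epf

Let $D_i^\pm$ be the summands with $\lambda_i=\pm(1,\dots,1)$, $p=\pm r(a_i,0)$
and all other weights zero. They are generated by exponential vertex operators for
the Heisenberg tensor factor of $U$, and they shift the parameter $P$ by
$\pm\Delta_i$, where $\Delta_i=\sum_j(\ell_{ij}-\ell'_{ij})$. Similarly,
$V_{(0;p)}$ shifts $P$ by $p\in D$. These summands and the $M_i$ generate $V$.

A nonsplit extension between two inequivalent irreducible $U$-modules, or its
contragredient, is a quotient of a Verma module. So (W2) implies, as for category
$\mathcal O$, that each $U$-module is a direct sum $N=\bigoplus_\beta N_\beta$
over the linkage classes $\beta\subset\h_\C$. We call these classes {\it blocks}.
Each $N_\beta$ has finite length. By unitriangularity, there is a unique
$\bW$-invariant measure $\m_N$ such that
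$$[N]=\sum_{P\in\h_\C/\bW}\m_N[P]\,[\pi_P],\qquad\m_N[P]\in\Z.$$
For $P\in\beta$, define effective divisors of degree $r$ on $\C^\times$ by
$$\Xi_i(\beta)=\sum_j[\e((P,\ell_{ij}))],\qquad
\Xi'_i(\beta)=\sum_j[\e((P,\ell'_{ij}))].$$

Now let $N$ be a $V$-module. Suppose that a mode of an element of $M_i$ has a
nonzero component $N_\beta\to N_{\beta'}$. Passing to irreducible subquotients
and applying Lemma \ref{fund}, we find $P\in\beta$ with
$P+\ell_{ij}-\ell'_{il}\in\beta'$ for some $j$ and $l$. Modes change weights by
integers, and $\|\ell_{ij}-\ell'_{il}\|^2=a_i+a_i^2$ is even. So
$\e((P,\ell_{ij}))=\e((P,\ell'_{il}))$. If $\theta$ is this number, then
\begin{equation}\label{step}
\Xi_i(\beta')-\Xi_i(\beta)=\Xi'_i(\beta')-\Xi'_i(\beta)=[\zeta_i\theta]-[\theta].
\end{equation}

\begin{lemma}\label{support}
If $N$ is a $V$-module and $N_\beta\ne0$, then
$\beta\subset\bigcup_\bw\Lambda_\bw^*$. If $N$ is irreducible, then all vectors
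in its blocks have the same class.
\end{lemma}
\pf
Since $V$ is simple, $D_i^+$ acts nontrivially from $N_\beta$ to
$N_{\beta+\Delta_i}$. It lies in the product of $r$ copies of $M_i$, so these two
blocks are joined by $r$ steps (\ref{step}). The steps preserve $\Xi_i-\Xi'_i$,
while the shift by $\Delta_i$ translates this divisor by $\zeta_i$. Hence
$\Xi_i(\beta)=\Xi'_i(\beta)$. The action of $V_{(0;p)}$ gives $(P,p)\in\Z$ for
$P\in\beta$ and $p\in D$. This proves the first assertion. The class is unchanged
by linkage and by the shifts $\ell_{ij}-\ell'_{il}$ and $p\in D$, which proves
the second.
\epf

\begin{lemma}\label{vacuum}
There is $y_0\in Y$ such that $\m_V=\m_{c_0}$, where
$c_0=(\sg\cdot\chi_1)\otimes\delta_{y_0}$.
\end{lemma}
\pf
Consider the vectors
$\sum\xi_{ij}(b_ie_{ij}-\ell'_{i,w_i(j)})+(0;p+p_0)$ with $\xi_i\in\rho+\Z^r$,
$p\in\Z^2$ and $p_1+p_2\equiv\sum a_i\deg\xi_i$ modulo $2$. They form a coset
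$y_0+\Lambda_\bw$, where $y_0\in Y$ does not depend on $\bw$. In the sum defining
$\m_{c_0}$, the terms with $\xi_{ij}=\xi_{il}$ for some $j\ne l$ cancel, since
composing $w_i$ with $(j\,l)$ changes only the sign. In the other terms, we use
$\bW$ to arrange that $\xi_i=\lambda_i+\rho$ with $\lambda_i$ dominant. By (W3),
the remaining sum over $\bw$ is $[V_\lambda]$.
\epf

\section{Correlation functions and $C_2$-cofiniteness}

For a linear functional $f$ on $V$ which vanishes on $C_2(V)$, put
$$G(v_1,\dots,v_n)=f(Y(v_1,z_1)\cdots Y(v_n,z_n)\mathbf1).$$

\begin{lemma}\label{degree}
$G$ is a rational function whose homogeneous components have degree at most $0$.
\end{lemma}
\pf
It is enough to treat homogeneous $f$ and $v_l$. By locality,
$G=g(z)/\prod_{j<l}(z_j-z_l)^N$ for a polynomial $g$. Since $f$ kills $v_{-j}v'$
for $j\ge2$, the function $G$ is translation invariant and stays bounded as any
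one variable tends to infinity. So $g$ has degree at most $d=N(n-1)$ in each
variable and is killed by $\sum_l\partial/\partial z_l$. It is therefore a lowest
weight vector in the $n$-th tensor power of the irreducible
$\mathfrak{sl}_2$-module of dimension $d+1$. Its degree is at most $nd/2$, which
is the degree of the denominator.
\epf

\begin{thm}\label{c2}
$V$ is $C_2$-cofinite.
\end{thm}
\pf
Put $R_V=V/C_2(V)$ and $R_U=U/C_2(U)=\C[\h_\C]^\bW$. Suppose that $t\in\h_\C$ and
that $f(u_{-1}v)=u(t)f(v)$ for $u\in U$ and $v\in V$. For $a\ge1$, the residue
theorem gives constants $c_{aj}$ such that
\begin{equation}\label{ward}
G(\dots,u_{-a}v_l,\dots)=\delta_{a,1}u(t)G+\sum_{l'\ne l}\sum_{j\ge0}
\frac{c_{aj}\,G(\dots,u_jv_{l'},\dots)}{(z_l-z_{l'})^{a+j}}.
\end{equation}

We first show that $R_V$ is a finite $R_U$-module. Take $t=0$, and let $f\ne0$ be
supported in a single weight $h$. It is nonzero on some $V_\lambda$, and so
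$h\ge h_\lambda$. Now $V_\lambda$ lies in a product of $n=O(1+\|\lambda\|)$
modules from a fixed finite list of $C_1$-cofinite summands. So $G\ne0$ for some
arguments in these modules. Formula (\ref{ward}) lowers the total weight of the
arguments. We may therefore take them in fixed finite-dimensional graded
complements of the subspaces $C_1$. Lemma \ref{degree} gives
$h\le\sum_l\mathrm{wt}\,v_l=O(1+\|\lambda\|)$. By (\ref{weight}), this bounds
$\lambda$, and hence $h$. The graded Nakayama lemma now proves the claim.

It remains to show that an algebra homomorphism $f:R_V\to\C$ can lie only over
$t=0$. The $\C^2$-component of $t$ vanishes, because $V$ contains the
$C_2$-cofinite lattice algebra of $D$. For $u\in U$, the mode $u_0$ is an
$R_U$-linear derivation of $R_V$. It preserves each minimal prime. It vanishes
on the quotient by that prime, since the quotient is a domain algebraic over the
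image of $R_U$. Thus $f(u_0v)=0$ for all $v$.

Fix $i$, and take $v_1,\dots,v_r\in M_i$ and $v_{r+1}\in D_i^-$. The product of
these modules contains $\mathbf1$, so $G$ is not always zero. By Lemma
\ref{degree}, there is a largest degree that occurs in $G$ as the arguments vary.
Let $G^{\rm top}$ be the component of this degree. By (\ref{ward}), it factors
through the tensor product of the fibers at $t$ of the $R_U$-modules
$M_i/C_2(M_i)$ and $D_i^-/C_2(D_i^-)$. It vanishes when $L(-1)$ is applied to one
argument, because differentiation lowers the degree. It also vanishes on the image
of the diagonal action of each $u_0$.

By Lemma \ref{fund}, all these operators are multiplications in a
finite-dimensional commutative algebra. So they have a common zero. It is given
by coordinates $t_{i,j_l}$ and $t_{i-1,j'_l}$ of $t$, for $l=1,\dots,r$, where
$t_0=\eta t_m$. The operators $L(-1)$ give
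$$b_it_{i,j_l}=b_{i-1}^{-1}t_{i-1,j'_l}.$$
On the last factor, $u_0$ acts as minus the derivative of $u$ along $\Delta_i$.
Taking for $u$ the power sums in $\W_i$, we obtain
$\sum_lt_{i,j_l}^n=\sum_jt_{ij}^n$ for all $n$. So the $t_{i,j_l}$ are the
coordinates of $t_i$, with their multiplicities. The same holds for $t_{i-1}$.
Hence the Hermitian norms satisfy $\|t_{i-1}\|=b_{i-1}b_i\|t_i\|$. Going around
the cycle, we find $\|t_i\|=\ep\|t_i\|$, and so $t=0$.
\epf

\section{Monodromy, pseudo-traces and rationality}

Let $N$ be a $V$-module, with generalized weight spaces $N_{[h]}$. By weak
associativity, a weight-preserving product of modes of elements of subspaces
$M,\dots,M'$ acts on $N_{[h]}$ as $o(v)$, for some $v$ in the product of these
subspaces. In particular, the operators $o(u)$ with $u\in U$ form a subalgebra
$\A_h$ of $\mathrm{End}\,N_{[h]}$. Different blocks have no common composition
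factor over $\A_h$. So $\A_h$ contains the projection $\Pi_{\beta,h}$ onto
$N_\beta\cap N_{[h]}$.

A {\it functional at $\beta$} is a functional on $V$ of the form
$\psi(v)=\psi^\circ(\Pi o(v)\Pi)$, where $\Pi=\Pi_{\beta,h}$ and $\psi^\circ$ is
linear. For an index $\lambda$, let $n(\lambda)$ be the sum of the positive
entries of $\lambda_1,\dots,\lambda_m$.

\begin{lemma}\label{mono}
Let $\lambda$ be an index such that the first entry of $\lambda_i$ is $0$, and
let $n\ge1$. Let $\psi$ be a functional at $\beta$ which vanishes on $V_\nu$
whenever $n(\nu)<n(\lambda)+n$, but not on $M_i^n\cdot V_\lambda$. Then there is
a block $\beta_+$ with the following properties:
\begin{enumerate}
\item The support of $\Xi_i(\beta_+)$ is contained in that of $\Xi_i(\beta)$.
\item The product of the points of $\Xi_i(\beta_+)$ is $\zeta_i^n$ times the
product of the points of $\Xi_i(\beta)$.
\item $\psi^\circ(\Pi A\,\Pi_{\beta_+,h'}B\,\Pi)\ne0$ for some $h'$, some mode
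$A$ from $V_\lambda$, and some product $B$ of $n$ modes from $M_i$ and modes from
$U$.
\end{enumerate}
\end{lemma}
\pf
Write $M_i=X\otimes X'$ and $V_\lambda=X_0\otimes X_0'$, where $X$ and $X_0$ are
the $\W_i$-factors. Since $m\ge2$, we have $X=L_{\square,0}$. Choose pure tensors
of homogeneous vectors $v_0\in V_\lambda$ and $v_1,\dots,v_n\in M_i$ such that
$$G(z)=\psi^\circ\big(\Pi Y(v_0,1)Y(v_n,z_n)\cdots Y(v_1,z_1)\Pi\big)\ne0.$$
This is a regular function on the space $\Omega$ of $n$-tuples of distinct points
of $\C\setminus\{0,1\}$. Let $L^i(\cdot)$ be the Virasoro modes of $\W_i$. Let
$\widetilde G(z,z')$ be the power series in $z-z'$ obtained from $G(z')$ by
replacing $v_l$ with $e^{(z_l-z'_l)L^i(-1)}v_l$ for $1\le l\le n$.

{\it Step 1. Analytic continuation.} We adapt the argument of \cite{H2}. Let
$N_\le$ be the sum of the weight spaces of $N_\beta$ with weights in $h-\N$.
Consider the module
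$$\mathcal O(\Omega)\otimes N_\le^*\otimes X_0\otimes X^{\otimes n}\otimes N_\le.$$
Let $\mathcal E$ be its quotient by the Ward identities for $f(z_0)Y(u,z_0)dz_0$.
Here $u\in\W_i$ has weight $d$, and $f$ is rational, has poles only at $1$,
$\infty$ and the $z_l$, and is $O(z_0^{d-1})$ at both $0$ and $\infty$. The modes
which occur at $0$ and $\infty$ then preserve $N_\le$ and $N^*_\le$.

The identity with $f=z_0^{d-1}/(z_0-z_l)$ expresses a tensor with $u_{-1}v$ in the
$l$-th place by tensors of smaller total weight in $X_0\otimes X^{\otimes n}$. The
same holds at the point $1$. Since $X$ and $X_0$ are $C_1$-cofinite, $\mathcal E$
is finitely generated. The operators $\partial/\partial z_l+L^i(-1)$, with
$L^i(-1)$ acting in the $l$-th place, preserve the relations. They make
$\mathcal E$ a flat vector bundle.

With the factors in $X'$ and $X'_0$ fixed, the correlation functions of $N$ at
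$z'$ define a vector in the dual fiber of $\mathcal E$, holomorphic in $z'$. The
series $\widetilde G(z,z')$ is one component of its parallel transport to $z$.
Hence $\widetilde G$ extends holomorphically to
$\widetilde\Omega\times\widetilde\Omega$, where $\widetilde\Omega$ is the universal
cover, and it is invariant under the diagonal action of $\pi_1(\Omega)$. The
functions $\widetilde G(\cdot,z')$ span a nonzero finite-dimensional
representation $\mathcal H$ of $\pi_1(\Omega)$. By the identity theorem, the
points $z'$ in any open set suffice to span $\mathcal H$.

{\it Step 2. The monodromy around $z_l=1$.} For $v\in M_i$ of $L^i(0)$-weight
$d$, the commutator formula gives the identity of power series in $a$
\begin{equation}\label{conj}
Y(e^{z(e^a-1)L^i(-1)}v,z)=e^{-ad}e^{aL^i(0)}Y(v,z)e^{-aL^i(0)}.
\end{equation}
Take $z'_l$ near $1$ and put $z_l-1=e^a(z'_l-1)$. For $a$ near the imaginary
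axis, $\widetilde G$ is single-valued as $z_l'$ goes around $1$. Its Laurent
coefficients in $z'_l-1$ are holomorphic in $a$. Their Taylor series at $a=0$ are
found by applying (\ref{conj}) to $Y(v_l,z'_l-1)v_0$. So they are finite sums of
exponentials in $a$. Each exponent is an $L^i(0)$-weight of a summand
$V_\nu\subset M_i\cdot V_\lambda$, minus the $L^i(0)$-weights of $v_l$ and $v_0$.

If $\nu_i\ne\lambda_i+\square$, then $n(\nu)=n(\lambda)$. In this case $\psi$
vanishes on $M_i^{n-1}\cdot V_\nu$, and $V_\nu$ does not contribute. If
$\nu_i=\lambda_i+\square$, the exponents are congruent modulo $\Z$ to
$(\square,\kappa_i\lambda_i-\lambda_{i+1})$, which is an integer. So the loop
around $z_l=1$ acts trivially on $\mathcal H$. Therefore $\mathcal H$ is a
representation of the fundamental group of the space of $n$-tuples of distinct
points of $\C^\times$.

{\it Step 3. Comparison of two regions.} Consider the region
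$0<|z_1|<\dots<|z_n|$, and the $n$ commuting operators on $\mathcal H$ given by
rotating the $z_l$ around $0$. Choose a joint eigenvalue. By Step 2, we can
compute it where $|z_n|<1$, and also where $|z_1|>1$.

In either subregion, put $z_l=e^{a'_l}z'_l$, expand in a Laurent series in $z'$,
and apply (\ref{conj}) as in Step 2. Insert block projections between the modes.
The coefficients become finite sums of exponential polynomials in the $a'_l$,
indexed by chains of blocks. If the mode of $v_l$ makes a step (\ref{step}) with
parameter $\theta_l$, it changes $L^i(0)$ by $b_iP_{ij}+\kappa_i/2$ modulo $\Z$.
So the term has generalized eigenvalue $C\theta_l$ under
$a'_l\mapsto a'_l+2\pi i$. The constant $C$ depends only on $i$ and on the
$\R^2$-component of $\beta$ modulo $\Z^2$, and it is the same in both subregions.

The chosen eigenvalue $(C\theta_1,\dots,C\theta_n)$ must occur in a nonzero term
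of each expansion. In the first, the modes of the $v_l$ lead from $\beta$ to a
block $\beta_+$, and Part 3 holds. In the second, they lead from a block
$\beta_-$ to $\beta$. Thus
$$\Xi_i(\beta_+)-\Xi_i(\beta)=\sum_l([\zeta_i\theta_l]-[\theta_l])
=\Xi_i(\beta)-\Xi_i(\beta_-).$$
This gives Part 2. It also gives $\Xi_i(\beta_+)+\Xi_i(\beta_-)=2\Xi_i(\beta)$,
and hence Part 1.
\epf

The lemma applies as follows. Suppose that a family of functionals at blocks
vanishes on $U$ but not on $V$. Choose $\nu$ with $n(\nu)$ minimal such that some
member $\psi$ is nonzero on $V_\nu$. The Heisenberg charges are constant on a
block, so those of $V_\nu$ vanish. Since the $\kappa_i$ are irrational, this means
that $p=0$ and $\deg\nu_i=0$ for all $i$. As $V_\nu\ne U$, some $\nu_i$ has
positive entries, with sum $n\ge1$. Replace these entries by $0$, and $p$ by
$-n(a_i,0)$. The resulting index $\lambda$ satisfies
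$V_\nu\subset M_i^n\cdot V_\lambda$. So Lemma \ref{mono} applies to $\psi$, and to
every other member of the family which is nonzero on $M_i^n\cdot V_\lambda$.

Let $N_0=V,N_1,\dots$ be the finitely many irreducible $V$-modules, and put
$\m_j=\m_{N_j}$.

\begin{prop}\label{lowest}
$\sum_j\m_j[0]^2\le1$.
\end{prop}
\pf
Let $N=\bigoplus_jN_j$, and let $h$ be the lowest weight of $\pi_0$. By Lemma
\ref{support}, all parameters $P$ occurring in $N$ are real. So no weight of $N$
is smaller than $h$, the space $N_{[h]}$ lies in the block $\{0\}$, and
$\dim(N_j)_{[h]}=\m_j[0]$. Since $\Xi_i(\{0\})=r[1]$, Parts 1 and 2 of Lemma
\ref{mono} cannot both hold at this block. Hence a functional on
$\mathrm{End}\,N_{[h]}$ which kills $o(U)$ also kills $o(V)$. That is,
$o(V)=o(U)$ on $N_{[h]}$. By Zhu's theory \cite{Z}, $o(V)$ is
$\prod_j\mathrm{End}\,(N_j)_{[h]}$. But $o(U)$ is a quotient of $\C[\h_\C]^\bW$
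supported at one point. So this algebra has dimension at most $1$.
\epf

Put $\ch_N(v,\tau)=\mathrm{Tr}_N\,o(v)\e(\tau(L(0)-c/24))$. For $v$ of weight $n$
in Zhu's grading \cite{Z}, put $(\mathcal SZ)(v,\tau)=\tau^{-n}Z(v,-1/\tau)$. The
trace formulas for free bosons (see \cite{DMN}) give
\begin{equation}\label{fock}
\mathcal S\,\ch_{\pi_P}=\int_\h\e(-(P,P'))\,\ch_{\pi_{P'}}\,dP'.
\end{equation}
The background charge does not affect this formula, since on the cylinder the
zero modes of the currents act by $P$. For fixed $\tau$, the functions
$P\mapsto\ch_{\pi_P}(u,\tau)$ with $u\in U$ are $\bW$-invariant polynomials times
$e^{\pi i\tau(P,P)}$. By (W1) and induction on the degree, every invariant
polynomial occurs.

\begin{prop}\label{nolog}
$\mathcal S\,\ch_V$ is a linear combination of the $\ch_{N_j}$.
\end{prop}
\pf
Let $N$ be a projective generator of the category of $V$-modules, and let
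$E=\mathrm{End}_V(N)^{\rm op}$. The $N_{[h]}$ are projective $E$-modules. So a
symmetric linear functional $\phi$ on $E$ defines pseudo-traces $\phi_h$ on
$\mathrm{End}_E\,N_{[h]}$. They satisfy $\phi_h(AB)=\phi_{h'}(BA)$ for $E$-linear
maps $A$ and $B$ between $N_{[h]}$ and $N_{[h']}$. We use Miyamoto's modular
invariance theorem \cite{Mi}, in the form proved by Gui and Zhang \cite{GZ} for
$\N$-graded $C_2$-cofinite algebras. It gives a $\phi$ such that
$$\mathcal S\,\ch_V(v,\tau)=\sum_h\phi_h\big(o(v)\e(\tau(L(0)-c/24))\big).$$

By Lemma \ref{vacuum}, (\ref{fock}) and Poisson summation, the restriction of
$\mathcal S\,\ch_V$ to $U$ is a sum of multiples of the $\ch_{\pi_P}$. So
$\phi_h(o(u))$ is a linear combination of ordinary traces on weight spaces of
$U$-modules, and $\phi_h$ kills the radical of $\A_h$.

Subtract from $\phi$ the combination of characters of simple $E$-modules which
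agrees with it on idempotents. This changes the function above by a combination of
the $\ch_{N_j}$. The new $\phi_h$ still kills the radical of $\A_h$, and it kills
all idempotents. So it vanishes on $\A_h$. It remains to show that the
functionals $\psi_{\beta,h}(v)=\phi_h(\Pi_{\beta,h}o(v)\Pi_{\beta,h})$, which
vanish on $U$, vanish on $V$.

Suppose that they do not, and choose $i$, $n$ and $\lambda$ as above. Let
$\Sigma$ be the nonempty set of blocks $\beta$ such that some $\psi_{\beta,h}$ is
nonzero on $M_i^n\cdot V_\lambda$. For $\beta\in\Sigma$, Part 3 of Lemma
\ref{mono} and the symmetry of the pseudo-trace give
$$\phi_{h'}(\Pi_{\beta_+,h'}B\,\Pi_{\beta,h}A\,\Pi_{\beta_+,h'})\ne0.$$
The operator $B\,\Pi_{\beta,h}A$ acts as $o(v)$ for some
$v\in M_i^n\cdot V_\lambda$. So $\beta_+\in\Sigma$. Iterating, we obtain effective
divisors of degree $r$ supported in one finite set. By Part 2, they are all
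distinct. This is impossible.
\epf

\begin{thm}\label{rational}
$V$ is rational, and its modules form a modular tensor category. The matrix $S^V$
defined by $\mathcal S\,\ch_{N_j}=\sum_lS^V_{jl}\ch_{N_l}$ is, up to sign, the
normalized $S$-matrix of this category. In particular, it is symmetric and
unitary.
\end{thm}
\pf
McRae \cite{Mc} proves the following for a simple, $\N$-graded,
self-contragredient, $C_2$-cofinite algebra with the property in Proposition
\ref{nolog}. Its modules form a factorizable finite ribbon category. Moreover,
$\mathcal S\,\ch_M$ is obtained from $\mathcal S\,\ch_V$ by inserting the open
Hopf link of $M$ into each trace. So $S^V$ exists, and $S^V_{jl}=S^V_{0l}h_{jl}$,
where $h_{jl}$ is the scalar by which the suitably oriented open Hopf link of
$N_j$ acts on $N_l$.

Rationality is now a theorem of Wang and Yang \cite{WY}. It can also be seen as
follows. The open Hopf link is a natural endomorphism of the identity functor. If
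two irreducible modules had a nonsplit extension, their columns in the invertible
matrix $S^V$ would be proportional, so the modules would be equivalent. Since the
unit object has no self-extensions \cite[Theorem 4.4.1]{EGNO}, it is projective,
and the category is semisimple. Then $V$ is rational by
\cite[Main Theorem 3]{Mc}.

If $V_{(0)}=\C\mathbf1$, the rest is Huang's theorem \cite{H1}. In general, we
have $S^V=\tilde s\Delta$, where $\tilde s$ is the matrix of Hopf links and
$\Delta$ is diagonal. Both $(S^V)^2$ and $\tilde s^2/\dim$ are the permutation
matrix of the contragredient, where $\dim$ is the global dimension. Hence
$\tilde s\Delta=\Delta'\tilde s$ for a diagonal matrix $\Delta'$. The vacuum row
of $\tilde s$ has no zero entry, so $\Delta$ is a scalar, with square $1/\dim$.
The relation $(ST)^3=S^2$ of the modular group fixes the orientation of the Hopf
link.
\epf

\section{Irreducible modules and modular tensor categories}

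\begin{thm}\label{modules}
For each irreducible $V$-module $N_j$, there is $c_j\in\LL$ with $\m_j=\m_{c_j}$.
Up to signs, the $c_j$ are exactly the functions $\chi_A\otimes\delta_y$, each
occurring once, and $S^V$ is the matrix of $\mathsf S$ in this basis.
\end{thm}
\pf
The characters converge on the upper half-plane. So the weight $h$ spaces of $N_j$
and of the Fock modules have dimension $e^{o(h)}$. Each block contains at most
$(r!)^m$ orbits, and so $|\m_j[P]|\le e^{o((P,P))}$. By Lemma \ref{support},
$\m_j$ is moderate and supported on $\bigcup_\bw\Lambda_\bw^*$. Evaluate
$\mathcal S\,\ch_{N_j}=\sum_lS^V_{jl}\ch_{N_l}$ on $U$ at $\tau=\sqrt{-1}$, and
use (\ref{fock}). This shows that $\m_j$ and $\sum_lS^V_{jl}\m_l$ satisfy the
hypotheses of Proposition \ref{poisson}. Hence $\m_j=\m_{c_j}$ and
$\mathsf Sc_j=\sum_lS^V_{jl}c_l$. By Proposition \ref{integral}, $c_j$ is a
nonzero integral combination of the $\chi_A\otimes\delta_y$. By Lemma
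\ref{support} and (\ref{average}), it is supported on one class.

Let $\Phi$ be the linear map to $\LL$, from the space with orthonormal basis
$\{N_j\}$, which sends $N_j$ to $c_j$. It intertwines the unitary operators $S^V$
and $\mathsf S$, and also the orthogonal projections onto the classes. By
Proposition \ref{schur}, $\Phi\Phi^*$ is multiplication by a class function
$\Gamma(w)\ge0$. Propositions \ref{integral} and \ref{lowest} give
$$\frac1{r!}\sum_w\Gamma(w)=\|\Phi^*(\chi_1\otimes\delta_0)\|^2
=\sum_j\m_j[0]^2\le1.$$
By Lemma \ref{vacuum}, $|c_0(w,0,y_0)|=1$ for every $w$. Since $c_0=\Phi N_0$, the
function $\Gamma$ has no zero. The operator $\Phi^*\Gamma^{-1}\Phi$ is an
orthogonal projection, and so
$$\frac1{r!}\sum_w\Gamma(w)^{-1}=(\Gamma^{-1}\Phi N_0,\Phi N_0)\le1.$$
Adding the two inequalities and using $\Gamma+\Gamma^{-1}\ge2$, we obtain
$\Gamma=1$.

Thus $\Phi$ is surjective and $\Phi^*\Phi$ is an orthogonal projection. Its
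diagonal entries $\|c_j\|^2$ are positive integers, so it is the identity.
Therefore the $c_j$ form an orthonormal basis of $\LL$. An integral vector of norm
one is a basis vector $\chi_A\otimes\delta_y$ up to sign.
\epf

We can now prove our main theorem.

\begin{thm}\label{main}
Let $r\ge2$, let $F\in SL(2,\Z)$ with $|\mathrm{tr}\,F|\ge4$, and let $k$ be an
aligned level, for any choice of $\vartheta$. Then the pair $(S,T)$ of type
$\mathrm{GL}_r$ or $\mathrm{U}_r$ defined in Section 1 is the modular data of a
pseudo-unitary modular tensor category.
\end{thm}
\pf
First let $\vartheta=\vartheta_0$. On $G_x$, the function $\sg$ is the sign
character up to a constant sign. So by Theorem \ref{modules}, for each label $A$
there is one irreducible module $N_A$ with
$c_A=(\sg\cdot\chi'_A)\otimes\delta_{y_0}$, where $\chi'_A=\pm\chi_A$. By Lemma
\ref{vacuum}, the unit label corresponds to $V$, and $\chi'_1=\chi_1$.

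The matrix $S^V$ is the tensor product of the Fourier transforms for $\LL^T$ and
for $Y$, up to the signs of the basis vectors. By the Verlinde formula, the
$Y$-label of a tensor product of modules with $Y$-labels $y$ and $y'$ is
$y+y'-y_0$. So the $N_A$ span a tensor subcategory $\mathcal C$. Its $S$-matrix is
proportional to the invertible matrix
$$S^\circ_{AA'}=\frac1{r!}\sum_w\frac1{|T_w|^{1/2}}\sum_{x,x'\in T_w}
\chi'_A(w,x)\chi'_{A'}(w,x')\langle x,x'\rangle_w^{-1}.$$
So $\mathcal C$ is modular. By Lemma \ref{disc}, the twist of $N_A$ is $q_w(x)$.

Let $\sigma$ be an automorphism of $\C$ which raises all values of the $q_w$ to
the $k$-th power. By (\ref{order}), $\sigma$ multiplies $|T_w|^{1/2}$ by a
constant sign if $\sigma(\ep)=\ep$, and by a constant sign times $\sg(w)$ if
$\sigma(\ep)=\ep^{-1}$. The lattices $\Lambda_w$ are positive definite of the same
rank. By Milgram's formula, $|T_w|^{-1/2}\sum_xq_w(x)$ is independent of $w$.
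Applying $\sigma$, we see that $k$ is aligned exactly when $\sigma(\ep)=\ep^{-1}$.
In that case $\pm\sigma(S^\circ)$ is the matrix $S'$ given by (\ref{S}) with
$\chi'_A$ in place of $\chi_A$. Thus the Galois conjugate $\mathcal C^\sigma$ has
modular data $(S',T)$.

We next check the signs. Let $N_o$ be the module with
$c_o=\pm\chi_1\otimes\delta_0$. The sign is positive, because $\m_o[0]$ is a
dimension. This is the only irreducible module which contains the lowest weight of
$\pi_0$. Hence
$$S^V_{Ao}=\lim_{\tau\to i\infty}
\frac{\ch_{N_A}(\mathbf1,-1/\tau)}{\ch_{N_o}(\mathbf1,\tau)}\ge0.$$
On the other hand, $S^V_{Ao}=(\mathsf Sc_A,c_o)=\frac12S'_{1A}$. Dimensions of
simple objects are nonzero, so $S'_{1A}>0$ for all $A$. Thus $\chi'_A=\chi_A$ and
$S'=S$. The dimensions in $\mathcal C^\sigma$ are positive, so it is
pseudo-unitary.

Any other $\vartheta$ has the form $\vartheta_0+\omega(2z_0,\cdot)$, where
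$z_0\in\frac12\Z^2/\Z^2$ is fixed by $F$. Put $z=(z_0,\dots,z_0)$. Passing from
$\vartheta_0$ to $\vartheta$ leaves $S$ unchanged and multiplies $T_{AA}$ by the
sign $\delta(A)=\langle z,x\rangle_w^k$. Let $Z$ be the label given by $z$ and the
trivial character. By (\ref{S}), the character $A\mapsto S_{AZ}/S_{1Z}$ of the
fusion ring is $\delta(A)\dim A$. Since the dimensions are positive, $\delta$ is a
$\Z/2\Z$-grading of $\mathcal C^\sigma$. Multiply the braiding of two odd objects,
and the twist of an odd object, by $-1$. The resulting ribbon category has the
required modular data.
\epf

\begin{cor}
Under the hypotheses of Theorem \ref{main}, the numbers
$$N_{AA'}^{A''}=\sum_B\frac{S_{AB}S_{A'B}\overline{S_{A''B}}}{S_{1B}}$$
are nonnegative integers for all labels $A$, $A'$ and $A''$.
\end{cor}

\begin{rema}
{\rm For $\ep=(3+\sqrt5)/2$, the word of $\eta F$ is $RL$ and the cycle has
length one. The two halves of $M_1$ then belong to the same $W$-algebra, and the
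separation of variables in Lemma \ref{mono} is not available. We do not prove
Theorem \ref{main} for this unit.}
\end{rema}

\end{document}
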